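# The sharp-interface limit of the Allen–Cahn equation with boundary contact energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Allen–Cahn equation with boundary contact energy converges to mean curvature flow with Young's angle, in every dimension, for every angle, and through singularities. Bounded-energy solutions converge, along subsequences, to a Brakke flow with contact angle that has integer multiplicity up to the boundary. This answers two questions of Marshall-Stevens, Takada, Tonegawa and Workman. We also show that the phases follow the capillary level-set flow. For smooth flows we obtain the optimal rate $\varepsilon$ for a class of contact energies that contains the smooth ones of Hensel and Moser, who obtained $\varepsilon^{1/2}$ in the plane.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded smooth domain with boundary $\Sigma$ (the *wall*) and inner unit normal $N$. We study
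$$
u_t=\Delta u-\varepsilon^{-2}W'(u)\ \text{ in }\Omega,\qquad \varepsilon\,\partial_Nu=\sigma'(u)\ \text{ on }\Sigma. \tag{1.1}
$$
This is the gradient flow of $E_\varepsilon(u)=\int_\Omega e+\int_\Sigma\sigma(u)$. The energy density $e$ and the *discrepancy* $\xi$ are
$$
e=\tfrac\varepsilon2|\nabla u|^2+\tfrac1\varepsilon W(u),\qquad \xi=\tfrac\varepsilon2|\nabla u|^2-\tfrac1\varepsilon W(u).
$$

All solutions take values in $[-1,1]$. We assume that $W,\sigma\in C^\infty([-1,1])$, that $W>0$ on $(-1,1)$, and that
$$
W(\pm1)=W'(\pm1)=0,\quad m_\pm:=\sqrt{W''(\pm1)}>0,\quad \sigma(-1)=\sigma'(\pm1)=0.
$$
Put $g=\sqrt{2W}\in C^\infty([-1,1])$, $\psi(s)=\int_{-1}^sg$ and $c_0=\psi(1)$. Let $q$ solve $q'=g(q)$, $q(0)=0$. We use two conditions, each for some $\lambda\in(0,1)$:

- **(A)** $|\sigma'|\le\lambda g$.
- **(B)** $\sigma(s)-\sigma(\pm1)\ge-\lambda|\psi(s)-\psi(\pm1)|$ for all $s$ and both signs.

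Condition (A) is the standing hypothesis of [KT, MTTW], and it implies (B). Under (B), Young's law $\sigma(1)=c_0\cos\alpha$ defines an angle $\alpha\in(0,\pi)$. The hypothesis of [HM, HL], namely $\sigma\ge\psi\cos\alpha$ with $\alpha\le\pi/2$, also implies (B).

### 1.2 Previous results

Modica [Mo2] found the $\Gamma$-limit of $E_\varepsilon$. Owen and Sternberg [OS] formally derived mean curvature flow with contact angle $\alpha$ from (1.1). The interior theory is due to Evans–Soner–Souganidis [ESS], Ilmanen [Il] and Tonegawa [To]. For $\sigma=0$, global convergence is proved in [KKR, MT, Ka]. Barles and Da Lio [BD] obtained level-set flows with other angles from boundary conditions of oblique-derivative type. Tashiro [Ta] constructed Brakke-type flows with contact angle by elliptic regularization.

For (1.1) with general $\sigma$, the best results known to me are the following.

- **Smooth flows, $n=2$.** Abels and Moser [AM] treat angles close to $90^\circ$. Hensel and Moser [HM] treat all angles, with $L^1$ rate $\varepsilon^{1/2}$. They reach the rate $\varepsilon$ only for $\sigma=\psi\cos\alpha$, where a tilted planar profile satisfies the boundary condition exactly.
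- **BV solutions.** Hensel and Laux [HL] prove convergence assuming that no energy is lost in the limit.
- **Varifolds.** Kagaya and Tonegawa [KT], for critical points, and Marshall-Stevens, Takada, Tonegawa and Workman [MTTW], for the flow, derive the angle condition assuming that $\xi\to0$ up to the wall. The latter paper leaves open both this assumption and convergence to an integer rectifiable Brakke flow with contact angle.

### 1.3 New results

Write $\mathcal H$ for $(n-1)$-dimensional Hausdorff measure. On $\overline\Omega$ define the measures $\mu^\varepsilon_t=e\,dx$ and $\omega_t^\varepsilon=\mu_t^\varepsilon+\sigma(u_\varepsilon)\mathcal H|_\Sigma$.

**Theorem 1 (Brakke flow).** Assume (A), and that $W$ has only one critical point in $(-1,1)$. Let $u_\varepsilon$ solve (1.1) along a sequence $\varepsilon\to0$, with $\sup E_\varepsilon(u_\varepsilon(0))<\infty$. Along a subsequence, for every $t\ge0$, we have $\omega_t^\varepsilon\rightharpoonup\omega_t$ and $u_\varepsilon(t)\to u(t)\in BV(\Omega;\{\pm1\})$ in $L^1$. Moreover:

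**(a)** For a.e. $t$, $\int_\Omega|\xi_\varepsilon|\to0$ and $\mu_t^\varepsilon\rightharpoonup\mu_t$. Also $u_\varepsilon(t)|_\Sigma\to\tilde u(t)\in BV(\Sigma;\{\pm1\})$ in $L^1(\Sigma)$.

**(b)** For a.e. $t$, the measure $c_0^{-1}\mu_t$ is $(n-1)$-rectifiable on $\overline\Omega$ with integer density $\theta_t\geq 0$. On $\Sigma$ we have $\tilde u(t)=(-1)^{\theta_t}\operatorname{tr}u(t)$ $\mathcal H$-a.e.

**(c)** There is a normal vector field $H\in L^2(\mu_t\,dt)$, vanishing on $\Sigma$, such that for a.e. $t$ and all $X\in C^1(\overline\Omega;\mathbb R^n)$ tangent to $\Sigma$,
$$
\int\operatorname{div}_{T\mu_t}X\,d\mu_t+c_0\cos\alpha\int_{\{\tilde u(t)=1\}}\operatorname{div}_\Sigma X\,d\mathcal H=-\int H\cdot X\,d\mu_t.
$$

**(d)** For all $0\le t_1<t_2$ and all nonnegative $\phi\in C^1(\overline\Omega\times[0,\infty))$,
$$
\omega_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\omega_t(\phi_t)+\int(H\cdot\nabla\phi-\phi|H|^2)\,d\mu_t\Big)dt.
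$$

Nothing is assumed about the limit, and energy is allowed to collect on the wall. Applied to stationary solutions, Theorem 1 removes the discrepancy assumption from [KT].

Next let $\mathcal M[f]=f_t-|\nabla f|\operatorname{div}(\nabla f/|\nabla f|)$. For $\Phi_0\in C(\overline\Omega)$, the problem
$$
\mathcal M[\Phi]=0\ \text{ in }\Omega,\qquad \partial_N\Phi=\cos\alpha\,|\nabla\Phi|\ \text{ on }\Sigma,\qquad\Phi(0)=\Phi_0 \tag{1.2}
$$
has a unique continuous viscosity solution for all time [Ba, IS]. In the next two theorems the initial data of $u_\varepsilon$ are continuous, and no energy bound is needed.

**Theorem 2 (level-set flow).** Assume (A). Suppose $u_\varepsilon(0)\to\pm1$ uniformly on compact subsets of $\{\pm\Phi_0>0\}\subset\overline\Omega$. Then $u_\varepsilon\to\pm1$ uniformly on compact subsets of $\{\pm\Phi>0\}\subset\overline\Omega\times(0,\infty)$.

Condition (A) is sharp here up to the endpoint $\lambda=1$. If $|\sigma'|>g$ somewhere, the conclusion can fail at the wall (§7.2).

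By a *smooth flow* on $[0,T]$ we mean nonempty sets $\Gamma_t=\{f(\cdot,t)=0\}\cap\overline\Omega$, where $f\in C^\infty(\mathbb R^n\times[0,T])$ satisfies $\nabla f\ne0$ and $\mathcal M[f]=0$ on $\Gamma_t$, and $\partial_Nf=\cos\alpha\,|\nabla f|$ on $\Gamma_t\cap\Sigma$.

**Theorem 3 (optimal rate).** Assume (B), and let $\Gamma_t$ be a smooth flow. Suppose that
$$
|u_\varepsilon(x,t)-\operatorname{sgn}f(x,t)|\le C\exp\Big(-\frac{\operatorname{dist}(x,\Gamma_t)}{C\varepsilon}\Big)\quad\text{on }\overline\Omega \tag{1.3}
$$
holds at $t=0$ with $C$ independent of $\varepsilon$. Then, with a larger $C$, it holds for all $t\in[0,T]$ and all small $\varepsilon$. In particular,
$$
\sup_{t\le T}\|\psi(u_\varepsilon)-c_0\mathbf 1_{\{f>0\}}\|_{L^1(\Omega)}\le C\varepsilon.
$$

The initial data constructed in [HM] satisfy (1.3). The rate is optimal because $|\nabla u_\varepsilon|\le C/\varepsilon$ at positive times.

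Theorem 1 is proved in §2. The main step is to show that the energy on the normal segments issuing from the wall converges in measure. Theorems 2 and 3 rest on a two-dimensional corner layer (§4), which we construct by minimizing a modification of the relative energy of [HM].

**Conventions.** Fix $\rho\in C^\infty(\overline\Omega)$ with $\rho>0$ in $\Omega$, $|\nabla\rho|\le1$, and $\rho=\operatorname{dist}(\cdot,\Sigma)$ near $\Sigma$. Near $\Sigma$, let $\pi$ be the nearest-point projection, put $N=\nabla\rho$, and let $\top$ denote the component orthogonal to $N$. We extend $\rho$, $\sigma$ and $W\ge0$ smoothly where needed. By parabolic regularity, all derivatives of $u_\varepsilon$ in the variables $(x/\varepsilon,t/\varepsilon^2)$ are uniformly bounded on $\overline\Omega\times[\varepsilon^2,\infty)$. All hypotheses are invariant under $u\to-u$, $\alpha\to\pi-\alpha$, after adding a constant to $\sigma$.

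## 2. Proof of Theorem 1

We quote three results.

- **Interior integrality** ([Il, To]; see also [MTTW, §1]). For bounded solutions with bounded energy and dissipation, $c_0^{-1}$ times the limit energy measure in the open set $\Omega$ is integer rectifiable for a.e. $t$.
- **Modica's inequality** [Mo1]. Bounded entire solutions of $\Delta U=W'(U)$ satisfy $\frac12|\nabla U|^2\le W(U)$.
- **Densities** [Si, Lemma 40.5]. The weight of an $(n-1)$-varifold with bounded first variation has finite density almost everywhere with respect to itself. Hence it is absolutely continuous with respect to $\mathcal H$.

### 2.1 Basic estimates

Put $j=-\varepsilon u_t\nabla u$, $\mathsf T=eI-\varepsilon\nabla u\otimes\nabla u$ and $D(t)=\int_\Omega\varepsilon u_t^2$, where $u=u_\varepsilon$. Then $e_t+\operatorname{div}j=-\varepsilon u_t^2$ and $\operatorname{div}\mathsf T=j$. With the boundary condition, these give
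$$
\frac d{dt}\omega_t^\varepsilon(\phi)=\omega_t^\varepsilon(\phi_t)+\int_\Omega j\cdot\nabla\phi-\int_\Omega\phi\,\varepsilon u_t^2, \tag{2.1}
$$
$$
\int_\Omega\mathsf T:\nabla X+\int_\Sigma\sigma(u)\operatorname{div}_\Sigma X^\top=-\int_\Omega j\cdot X-\int_\Sigma\ell\,X\cdot N, \tag{2.2}
$$
where $\ell=\frac\varepsilon2|\nabla^\top u|^2+\frac1\varepsilon\big(W(u)-\frac12\sigma'(u)^2\big)$.

Taking $\phi=1$ gives $\int_\Omega e\le C$ and $\int_0^\infty D\le C$, and so $\int_\Omega|j|\le C\sqrt D$. Taking $X=\nabla\rho$ and using (A) gives, as in [KT, MTTW],
$$
\int_\Sigma\big(\varepsilon|\nabla^\top u|^2+\varepsilon^{-1}W(u)\big)\le C\int_\Sigma\ell\le C(1+\sqrt D). \tag{2.3}
$$

For small $\delta$ we also have
$$
\int_{\{|u|>1-\delta\}}e\le C\delta\,(1+\sqrt{\varepsilon D}). \tag{2.4}
$$
To see this, let $h(s)=\pm1-s$ for $\pm s\ge1-\delta$, and $h(s)=\delta s/(1-\delta)$ in between. Testing (1.1) with $\varepsilon h(u)$ gives
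$$
\int_\Omega\big(-\varepsilon h'(u)|\nabla u|^2-\varepsilon^{-1}W'(u)h(u)\big)=\int_\Omega\varepsilon u_th(u)+\int_\Sigma\sigma'(u)h(u).
$$
The left integrand is at least $e$ where $|u|>1-\delta$, and at least $-C\delta e$ elsewhere. Since $|h|\le\delta$, (2.4) follows.

By (2.1) and Helly's theorem, $\omega_t^\varepsilon$ converges for all $t$ along a subsequence. The functions $\psi(u_\varepsilon)$ are bounded in $L^\infty_tBV_x\cap C_t^{1/2}L^1_x$. So we may also assume $u_\varepsilon(t)\to u(t)\in BV(\Omega;\{\pm1\})$ for all $t$.

### 2.2 The positive part of the discrepancy

**Lemma 2.1.** For every compact interval $I\subset(0,\infty)$, $\int_I\int_\Omega\xi_\varepsilon^+\to0$.

*Proof.* Fix $\delta,\kappa>0$. The set $Z=\{|u_\varepsilon|\le1-\delta\}\subset\Omega\times I$ has measure at most $C_\delta\varepsilon$. We show that $\varepsilon\xi\le\kappa$ on $Z$, outside a set of measure $O(\varepsilon^2)$.

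Away from the wall we argue as in [Ch]. There is $L$ such that, for small $\varepsilon$, we have $\varepsilon\xi(x,t)\le\kappa$ whenever
$$
\operatorname{dist}(x,\Sigma)\ge L\varepsilon\quad\text{and}\quad\int_{B_{L\varepsilon}(x)}(\varepsilon^2u_t(\cdot,t))^2\le\varepsilon^{n+1}.
$$
Otherwise, rescaling would produce an entire solution violating Modica's inequality. Since $\iint(\varepsilon^2u_t)^2\le C\varepsilon^3$, the second condition fails on a set of measure at most $CL^n\varepsilon^2$.

Now let $(x,t)\in Z$ with $\operatorname{dist}(x,\Sigma)<L\varepsilon$. We claim that $|u_\varepsilon(\pi(x),t)|\le1-\delta'$ for some $\delta'(\delta,L)>0$ and all small $\varepsilon$. If not, parabolic rescaling gives a half-space solution $U$ with $|U|\le1$ and $U(0,0)=\pm1$, such that $U(\cdot,0)$ is not constant. But $\partial_NU(0,0)=\sigma'(\pm1)=0$, which contradicts the strong maximum principle and Hopf's lemma.

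By (2.3), the set $\{|u_\varepsilon|\le1-\delta'\}\cap(\Sigma\times I)$ has measure $O(\varepsilon)$. So the part of $Z$ within distance $L\varepsilon$ of the wall has measure $O(\varepsilon^2)$.

Since $\xi\le C/\varepsilon$, (2.4) now gives $\limsup\iint\xi^+\le C\delta+C_\delta\kappa$. Let $\kappa\to0$ and then $\delta\to0$. ∎

After passing to a subsequence, $\int_\Omega\xi_\varepsilon^+(t)\to0$ for a.e. $t$.

### 2.3 Integrality on the wall

The next lemma is a variant of Allard's strong constancy lemma [Al].

**Lemma 2.2.** Let $F_i,A_i,b_i$ be smooth functions supported in a fixed ball of $\mathbb R^k$, with $\nabla F_i=\operatorname{div}A_i+b_i$ and $\sup\|b_i\|_{L^1}<\infty$. Suppose $F_i\rightharpoonup F$ as measures, and let $F^{ac}$ be the density of the absolutely continuous part of $F$. Then for $\kappa>0$,
$$
\limsup_i|\{|F_i-F^{ac}|>\kappa\}|\le C_k\kappa^{-1}\limsup_i\|A_i\|_{L^1}.
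$$

*Proof.* We have $F_i=\mathcal RA_i+\mathcal K*b_i$. Here $\mathcal R=\Delta^{-1}\operatorname{div}\operatorname{div}$ is of weak type $(1,1)$, and $\mathcal K=c_kx/|x|^k$.

Let $\eta_\delta$ be a radial mollifier supported in $B_\delta$. By the mean value property, $\mathcal K*\eta_\delta=\mathcal K$ outside $B_\delta$. Thus $\|\mathcal K-\mathcal K*\eta_\delta\|_{L^1}\le C\delta$, and
$$
\|F_i-F_i*\eta_\delta\|_{L^{1,\infty}}\le C\|A_i\|_{L^1}+C\delta\|b_i\|_{L^1}.
$$
Finally, $F_i*\eta_\delta\to F*\eta_\delta$ uniformly as $i\to\infty$, and $F*\eta_\delta\to F^{ac}$ a.e. as $\delta\to0$. ∎

**Proposition 2.3.** Fix $t>0$ at which $\int\xi_\varepsilon^+\to0$ and interior integrality holds. Along any subsequence on which $D_\varepsilon(t)$ is bounded, statements (a) and (b) hold at time $t$. Moreover $\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\rightharpoonup\mathbf n\otimes\mathbf n\,\mu_t$, where $\mathbf n$ is a unit normal of $\mu_t$. The limits do not depend on this subsequence.

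*Proof.* We omit $t$. Step 5 identifies the limits uniquely, so we may pass to further subsequences freely.

Assume $\mu^\varepsilon\rightharpoonup\mu$ and $\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\rightharpoonup\mathsf A\mu$. Then $\mathsf A\ge0$, and $\operatorname{tr}\mathsf A\le1$ because $\xi_\varepsilon^+\to0$. By (2.3), $\psi(u_\varepsilon)$ is bounded in $BV(\Sigma)$ and $\int_\Sigma W(u_\varepsilon)\to0$. So we may assume $u_\varepsilon|_\Sigma\to\tilde u\in BV(\Sigma;\{\pm1\})$ in $L^1$.

*Step 1: the discrepancy vanishes.* In $\Omega$, the divergence of $(I-\mathsf A)\mu$ is a finite measure. Blow up at a $\mu$-typical point $x$, as in [AS]. This shows that $(I-\mathsf A(x))\mathcal H|_{T_x\mu}$ is divergence free, so $\mathbf n\cdot\mathsf A\mathbf n=1$.

On $\Sigma$, set $\mathbf n=N$. Choose $\chi\in C_c^\infty([0,\infty))$ with $\chi(s)=s$ near $0$, and use $X=r\chi(\rho/r)N$ in (2.2). This field vanishes on $\Sigma$ and is $O(r)$. As $r\to0$, $\nabla X$ converges boundedly to $\mathbf 1_\Sigma N\otimes N$. Letting $\varepsilon\to0$ and then $r\to0$ gives $\int_\Sigma(1-N\cdot\mathsf AN)\,d\mu=0$.

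Thus $\mathbf n\cdot\mathsf A\mathbf n=1$ $\mu$-a.e. on $\overline\Omega$. Since $\mathsf A\ge0$ and $\operatorname{tr}\mathsf A\le1$, this forces $\mathsf A=\mathbf n\otimes\mathbf n$. Taking traces gives $\int\xi_\varepsilon\to0$, and hence $\int|\xi_\varepsilon|\to0$. We also obtain
$$
\limsup_{\varepsilon\to0}\int_{\{\rho<2r\}}\varepsilon|\nabla^\top u_\varepsilon|^2\le\mu(\{0<\rho\le2r\})=:o_r, \tag{2.5}
$$
where $o_r\to0$ as $r\to0$.

*Step 2: absolute continuity.* Consider the varifold with weight $\mu+(c_0+\sigma(\tilde u))\mathcal H|_\Sigma$ and planes $\mathbf n^\perp$. By (2.2) and (2.3), it has bounded first variation in $\mathbb R^n$. Hence $\mu|_\Sigma=c_0\theta\,\mathcal H|_\Sigma$ for some $0\le\theta\in L^1(\Sigma)$.

*Step 3: energy on normal segments.* For $z\in\Sigma$ let $m_{\varepsilon,r}(z)=\int_0^re(z+sN)\,ds$. We claim that for every $\kappa>0$,
$$
\lim_{r\to0}\limsup_{\varepsilon\to0}\mathcal H(\{|m_{\varepsilon,r}-c_0\theta|>\kappa\})=0. \tag{2.6}
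$$

Let $\zeta_r(\rho)$ be a smooth cutoff, equal to $1$ for $\rho\le r$ and to $0$ for $\rho\ge2r$. Let $\hat m$ be the density of $\pi_\#(\zeta_r\mu^\varepsilon)$ on $\Sigma$. Then $\limsup_\varepsilon\|\hat m-m_{\varepsilon,r}\|_{L^1}\le C(r+o_r)$. The weak limit of $\hat m$ differs from $c_0\theta\mathcal H|_\Sigma$ by a measure of mass at most $o_r$.

For a tangent field $Y$ on $\Sigma$, use $X=\zeta_r\,Y\circ\pi$ in (2.2). Since $D\pi=I-N\otimes N+O(\rho)$, we get
$$
\int_\Sigma(\hat m+\sigma(u_\varepsilon))\operatorname{div}_\Sigma Y=\int_\Sigma(A:\nabla Y+b\cdot Y),
$$
with
$$
\|A\|_{L^1}\le C\int_{\{\rho<2r\}}\big(re+\varepsilon|\nabla u_\varepsilon||\nabla^\top u_\varepsilon|\big),\qquad\|b\|_{L^1}\le C/r.
$$
By (2.5), $\limsup_\varepsilon\|A\|_{L^1}\le C(r+\sqrt{o_r})$.

For fixed $r$, apply Lemma 2.2 in charts, using a fixed partition of unity. Derivatives of the partition and of the metric contribute only to $b$, and the conclusion of the lemma does not depend on the size of $b$. Since $\sigma(u_\varepsilon)$ converges in $L^1(\Sigma)$, letting $r\to0$ proves (2.6).

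*Step 4: counting layers.* Along a subsequence, $u_\varepsilon(\cdot+rN)\to u(\cdot+rN)$ in $L^1(\Sigma)$ for a.e. $r$. These limits tend to $\operatorname{tr}u$ as $r\to0$ outside a null set. Using also (2.5) and (2.6), choose a further subsequence and $r_\varepsilon\to0$ slowly, with $r_\varepsilon\ge\varepsilon$, so that the following holds for a.e. $z$. With $w(s)=u_\varepsilon(z+sN)$,
$$
m_{\varepsilon,r_\varepsilon}(z)\to c_0\theta(z),\qquad w(0)\to\tilde u(z),\qquad w(r_\varepsilon)\to\operatorname{tr}u(z),
$$
$$
\int_0^{r_\varepsilon}\big(|\xi_\varepsilon|+\varepsilon|\nabla^\top u_\varepsilon|^2\big)(z+sN)\,ds\to0.
$$

Put $\xi^1=\frac\varepsilon2w'^2-\frac1\varepsilon W(w)$. Then $\int_0^{r_\varepsilon}|\xi^1|\to0$, and $\varepsilon\xi^1$ is $C/\varepsilon$-Lipschitz. So $\varepsilon\xi^1\to0$ uniformly on $[0,r_\varepsilon]$.

Fix $\delta>0$. For small $\varepsilon$ it follows that $w'\ne0$ on $\{|w|\le1-\delta\}$. This set therefore consists of $k_\varepsilon$ complete monotone crossings of $[-1+\delta,1-\delta]$, where
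$$
k_\varepsilon\in\mathbb K(z):=\{k\in\mathbb N_0:(-1)^k=\tilde u(z)\operatorname{tr}u(z)\}.
$$
We have $0\le e-|\psi(w)'|\le|\xi^1|+\frac\varepsilon2|\nabla^\top u_\varepsilon|^2$. So the crossings carry total energy $k_\varepsilon c_\delta+o(1)$, where $c_\delta=\psi(1-\delta)-\psi(-1+\delta)$. By Fatou's lemma and (2.4),
$$
\int_\Sigma\operatorname{dist}\big(c_0\theta(z),c_\delta\mathbb K(z)\big)\,d\mathcal H\le C\delta.
$$
Letting $\delta\to0$ gives $\theta(z)\in\mathbb K(z)$ a.e., which proves (b).

*Step 5: uniqueness.* In $\Omega$ we have $\mu=\omega$. On $\Sigma$, the density of $\omega$ is $c_0\theta+\sigma((-1)^\theta\operatorname{tr}u)$. This is strictly increasing in $\theta\in\mathbb N_0$ because $|\sigma(1)|<c_0$. Hence $\omega$ and $u$ determine $\theta$, $\mu$ and $\tilde u$. ∎

### 2.4 Conclusion

Fix a metric for weak convergence of matrix-valued measures of bounded mass. Let $\mathfrak d_{\varepsilon,\varepsilon'}(t)$ be the sum of $\|u_\varepsilon-u_{\varepsilon'}\|_{L^1(\Sigma)}$, of $\int|\xi_\varepsilon|$, and of the distance between the measures $\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon$ for the two indices.

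By Proposition 2.3, $\mathfrak d_{\varepsilon,\varepsilon'}\mathbf 1_{\{D_\varepsilon,D_{\varepsilon'}\le K\}}\to0$ a.e. as $\varepsilon,\varepsilon'\to0$, for every $K$. Since $|\{D_\varepsilon>K\}|\le C/K$, it follows that $\mathfrak d_{\varepsilon,\varepsilon'}\to0$ locally in measure. So the three quantities converge for a.e. $t$ along one subsequence. By Fatou's lemma, $\liminf D_\varepsilon(t)<\infty$ for a.e. $t$, and Proposition 2.3 describes the limits. This proves (a) and (b).

For $X\in C_c(\overline\Omega\times[0,\infty);\mathbb R^n)$, Cauchy–Schwarz gives
$$
\limsup\Big|\iint j\cdot X\Big|^2\le C\iint(X\cdot\mathbf n)^2\,d\mu_t\,dt.
$$
Hence, along a subsequence, $j\,dx\,dt\rightharpoonup H\,d\mu_t\,dt$ with $H\in L^2$ parallel to $\mathbf n$. This convergence also holds on every time interval, since $\int_\Omega|j|$ is bounded in $L^2(dt)$. Integrating (2.2) against functions of time and passing to the limit gives the identity in (c).

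Next use the test function $\phi\,r\chi(\rho/r)$ in (2.1), with $\phi\in C_c^1(\overline\Omega\times(0,\infty))$, and integrate in time. Every term is $O(r)$ except $\iint\phi\chi'(\rho/r)\,j\cdot N$. Therefore $\int\!\int_\Sigma\phi\,H\cdot N\,d\mu_t\,dt=0$, and so $H=0$ on $\Sigma$.

Finally, $\varepsilon u_t^2\ge2j\cdot X-\varepsilon|\nabla u|^2|X|^2$. Multiply by $\phi$, pass to the limit, and let $X\to H$ in $L^2$. This gives $\liminf\iint\phi\,\varepsilon u_t^2\ge\iint\phi|H|^2\,d\mu_t\,dt$ on every time interval. Now (d) follows from (2.1). ∎

## 3. Estimates near the wells

From now on we assume (B). It implies $\sigma''(\pm1)\ge-\lambda m_\pm$. Fix $\lambda'\in(\lambda,1)$ and $A>0$ with $\lambda'A/(1+A)>\lambda$. For $0\le\beta\le\lambda'\min m_\pm$ put
$$
p_\pm^\beta(y)=e^{-\beta y}+Ae^{-\lambda'm_\pm y},\qquad y\ge0.
$$
The function $p=p_\pm^\beta$ satisfies $0\le p''\le(\lambda'm_\pm)^2p$ and $-p'(0)\ge\frac{A}{1+A}\lambda'm_\pm p(0)$. So there are $c_1,\delta_1\in(0,1)$, independent of $\beta$, such that for $|z\mp1|\le\delta_1$,
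$$
-p''+W''(z)p\ge2c_1p,\qquad-p'(0)+\sigma''(z)p(0)\ge2c_1p(0). \tag{3.1}
$$

**Lemma 3.1.** There is $\kappa>0$ such that the following holds for every $M$ and all $\varepsilon\le\varepsilon_0(M)$. Let $F$ be smooth on $\overline\Omega\times[t_0,t_1]$, with $|\nabla F|\le\kappa$ and $|F_t|+|\Delta F|\le M$. Suppose that $u_\varepsilon\ge1-\delta_1$ on $\{F>0\}$, and that $1-u_\varepsilon\le A_0e^{-F/\varepsilon}$ at $t=t_0$, where $A_0\ge2$. Then $1-u_\varepsilon\le(1+A)A_0e^{-F/\varepsilon}$ everywhere.

*Proof.* On $\{F>0\}$, the function $U=1-u_\varepsilon$ satisfies
$$
\varepsilon^2(U_t-\Delta U)+W''(z)U=0,\qquad-\varepsilon\partial_NU+\sigma''(z')U=0,
$$
with intermediate values $z,z'\in[1-\delta_1,1]$. Let $Z=A_0p_+^0(\rho/\varepsilon)e^{-F/\varepsilon}$. By (3.1), both operators applied to $Z$ are at least $(2c_1-C\kappa-C_M\varepsilon)Z\ge0$. On $\{F\le0\}$ we have $U\le2\le Z$. The maximum principle gives $U\le Z$. ∎

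## 4. The corner layer

We construct the profile at the contact line with a small forcing of size $\eta$. The forcing will later absorb the errors caused by curvature and by the motion of the contact line.

**Proposition 4.1.** There are $\gamma\in(0,\lambda'\min m_\pm]$ and $\eta_0,C>0$ with the following property. For $0\le\eta\le\eta_0$ and $a=\cos\alpha+\eta$, there is a smooth $V:\mathbb R\times[0,\infty)\to[-1,1]$ solving
$$
V_{ss}+2aV_{sy}+V_{yy}=W'(V)+\eta\gamma e^{-\gamma y}g(V),\qquad aV_s+V_y=\sigma'(V)\ \text{ at }y=0, \tag{4.1}
$$
such that
$$
|V-\operatorname{sgn}s|+|\nabla V|+|D^2V|\le Ce^{-|s|/C}, \tag{4.2}
$$
$$
(1+|s|+y)\big(|V_y|+|\nabla V_y|\big)\le C(e^{-\gamma y}+\eta). \tag{4.3}
$$
Moreover $V_s\ge0$. On each strip $\{|s|\le R\}$, both $V_s$ and $g(V)$ have a positive lower bound independent of $\eta$.

*Proof.* We work in the half-plane with coordinates $(x,y)$, $y>0$. Let $\gamma\le1$, and let $\eta\le\gamma$ be small. Until $\gamma$ is fixed in Step 4, all constants are independent of $\gamma$ and $\eta$.

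Put $b=\sqrt{1-a^2}$. Define a unit vector field $\nu(y)=(\nu_1,\nu_2)$ by
$$
\nu_2=\cos\alpha+\eta(1-e^{-\gamma y}),\qquad\nu_1>0.
$$
Then $|\nu-(b,a)|\le C\eta e^{-\gamma y}$. Let $\tau=\sigma-\psi\cos\alpha$. Since $\tau$ and $\tau'$ vanish at $\pm1$, we have $|\tau|\le CW$.

Write $S_L=\mathbb R\times(0,L)$. Let $\mathcal A$ be the class of functions $v$ with $|v|\le1$ and $v-q(x)\in H^1(S_L)$ for all $L$. We minimize over $\mathcal A$ the functional
$$
J(v)=\mathcal E_v(0)+\int_{\mathbb R}\tau(v(x,0))\,dx,\qquad\mathcal E_v(y)=\frac12\int_y^\infty\!\!\int_{\mathbb R}|\nabla v-g(v)\nu|^2.
$$
Note that $J(q(bx+ay))\le C+C\eta^2/\gamma\le C$.

*Step 1: coercivity.* Put $\mathsf e(v)=\frac12|\nabla v|^2+W(v)$. Then
$$
\tfrac12|\nabla v-g(v)\nu|^2=\mathsf e(v)-\nu_2\partial_y\psi(v)-\nu_1\partial_x\psi(v). \tag{4.4}
$$
Also $|\partial_y\psi(v)|\le\mathsf e(v)$, and $\int\partial_x\psi(v)\,dx=c_0$ for a.e. $y$. Thus, for every $y\ge0$,
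$$
\int_y^{y+1}\!\!\int_{\mathbb R}\mathsf e(v)\le C(1+\mathcal E_v(0)). \tag{4.5}
$$

For $w:[0,L]\to[-1,1]$ define
$$
Q(w)=\int_0^L\big(\tfrac12w'^2+W(w)\big),\qquad\Pi(w)=Q(w)-\int_0^L\nu_2\,\psi(w)'+\tau(w(0)).
$$
Choose $y_*$ with $W(w(y_*))\le Q/L$. Then $|\psi(w(y_*))-\psi(k)|\le CQ/L$ for some $k\in\{\pm1\}$. Using $\sigma(k)=\psi(k)\cos\alpha$, (B), and $|\cos\alpha|\le\lambda$, we get
$$
\begin{aligned}
\Pi(w)&\ge(1-\eta)Q+\sigma(w(0))-\psi(w(L))\cos\alpha\\
&\ge(1-\eta)Q-\lambda|\psi(w(0))-\psi(k)|-\lambda|\psi(w(L))-\psi(k)|\\
&\ge(1-\eta-\lambda-C/L)\,Q.
\end{aligned}
$$
Fix $L$ large and take $\eta$ small, so that $\Pi\ge cQ$. By (4.4),
$$
J(v)=\int_{\mathbb R}\Big(\frac12\int_0^Lv_x^2\,dy+\Pi(v(x,\cdot))\Big)dx+\mathcal E_v(L)-c_0\int_0^L\nu_1. \tag{4.6}
$$
So $J$ is bounded below. Moreover $J(v)\le C$ implies $\int_{S_L}\mathsf e(v)\le C$. Since $|\partial_yW(v)|\le C\mathsf e(v)$, this bounds $\int W(v(x,0))\,dx$. Therefore $J(v)\le C$ also implies $\mathcal E_v(0)\le C$.

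*Step 2: a one-dimensional estimate.* Let $\beta$ range in a compact subset of $(0,1]$. Let $w:\mathbb R\to[-1,1]$ satisfy $w-q\in H^1$, and put $r=w'-\beta g(w)$. We claim there is $\delta_2>0$ such that
$$
\|r\|_{L^2}\le\delta_2\quad\Longrightarrow\quad\|w-q(\beta(\cdot-x_0))\|_{H^1}\le C\|r\|_{L^2}\ \text{ for some }x_0. \tag{4.7}
$$

Choose $x_0$ with $w(x_0)=0$. The difference $h=w-q(\beta(\cdot-x_0))$ solves $h'=kh+r$, $h(x_0)=0$, where $k$ is $\beta$ times a mean value of $g'$. Recall that $g'(1)<0<g'(-1)$. So, as long as $|h|$ is small, $\pm k\le-c$ for $\pm(x-x_0)\ge C$. Duhamel's formula then gives $|h|\le Ce^{-c|\cdot|}*|r|$. This keeps $|h|$ small, so by continuation the bound holds on all of $\mathbb R$. Young's inequality yields (4.7).

*Step 3: existence and monotonicity.* Let $v_k$ be a minimizing sequence. Since $\mathcal E_{v_k}(0)\le C$, there are $y_k\le C$ at which (4.7) applies to $v_k(\cdot,y_k)$, with $\beta=\nu_1(y_k)$. After translating in $x$, we have $\|v_k(\cdot,y_k)-q\|_{L^2}\le C$.

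By (4.5), $v_k-q$ is then bounded in $H^1$ of every strip. So a subsequence converges weakly to some $v\in\mathcal A$, with $\|v-q\|_{H^1(S_1)}\le C$. The $x$-integrand in (4.6) is nonnegative, and its integral over any bounded interval is weakly lower semicontinuous. So is $\mathcal E_v(L)$. Hence $v$ is a minimizer.

In Steps 3 and 4, extend $g$ and $\tau$ by zero outside $[-1,1]$. Truncation to $[-1,1]$ does not increase $J$, so the constraint $|v|\le1$ may be ignored. By (4.4), the Euler–Lagrange equations are
$$
\Delta v=W'(v)+\nu_2'g(v),\qquad v_y=\sigma'(v)\ \text{ at }y=0. \tag{4.8}
$$
Thus $v$ is smooth, with uniformly bounded derivatives. The function $V$ defined by $v(x,y)=V(bx+ay,y)$ solves (4.1).

Let $v^h=v(\cdot+h,\cdot)$ with $h>0$. Since $J(v\vee v^h)+J(v\wedge v^h)=2J(v)$, the function $v\vee v^h$ is also a minimizer and solves (4.8). By the strong maximum principle, either $v^h\ge v$ everywhere or $v^h\le v$ everywhere. Iterating the second alternative would give $v\equiv1$. Hence $V_s\ge0$.

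*Step 4: decay away from the wall.* Write $\mathcal E=\mathcal E_v$. We claim that for a.e. $y$,
$$
\mathcal E(y)\le C_1\big(-\mathcal E'(y)+\eta^2\gamma^{-1}e^{-2\gamma y}\big). \tag{4.9}
$$
If $-2\mathcal E'(y)\ge\delta_2^2$, this follows from $\mathcal E\le C$. Otherwise (4.7) gives
$$
v(x,y)=q(b(x-x_0))+h(x),\qquad\|h\|_{H^1}^2\le C\big(-\mathcal E'(y)+\eta^2e^{-2\gamma y}\big).
$$
At heights $y'>y$, replace $v$ by
$$
q\big(b(x-x_0)+a(y'-y)\big)+(1+y-y')_+\,h(x).
$$
Since $g$ is Lipschitz, the energy of this competitor above height $y$ is at most $C\|h\|_{H^1}^2+C\eta^2\gamma^{-1}e^{-2\gamma y}$. Minimality gives (4.9).

Now fix $\gamma\le\min\{1,\,1/(4C_1),\,\lambda'm_\pm\}$. Integrating (4.9) gives
$$
\mathcal E(y)\le C\Theta(y)^2,\qquad\Theta(y):=e^{-2\gamma y}+\eta e^{-\gamma y}.
$$
In the variables $(x,y)$, the derivative $V_y$ is
$$
z=v_y-\tfrac abv_x=(-\tfrac ab,1)\cdot\big[(\nabla v-g(v)\nu)+g(v)(\nu-(b,a))\big].
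$$
With (4.5), this gives $\|z\|_{L^2(\mathbb R\times(y,y+1))}\le C\Theta(y)$. Also $\Delta z=(W''(v)+\nu_2'g'(v))z+\nu_2''g(v)$. Use interior estimates for $y\ge1$ and the uniform bounds for $y\le1$. We obtain
$$
|V_y|+|\nabla V_y|\le C\Theta(y). \tag{4.10}
$$

*Step 5: decay away from the interface.* Summing the $L^2$ bounds on $V_y$ gives $\|V(\cdot,y)-\operatorname{sgn}\|_{L^2}\le C$ for all $y$. By monotonicity, $|V-\operatorname{sgn}s|\le C|s|^{-1/2}$. Fix $R_0\ge1$ such that
$$
|V-\operatorname{sgn}s|\le\delta_1/2\quad\text{and}\quad|q(s)-\operatorname{sgn}s|\le\delta_1/2\qquad\text{for }|s|\ge R_0. \tag{4.11}
$$

On $\{\pm s>R_0\}$, the function $1\mp V$ solves a linear problem whose zeroth-order coefficients are those of (3.1), up to $O(\eta)$. For small $\eta_0$ and $\kappa'$, both $p_\pm^0(y)$ and $p_\pm^0(y)e^{-\kappa'|s|}$ are strict supersolutions. The first is bounded above and away from zero, so the maximum principle holds for bounded functions on this domain. Hence $1\mp V\le Ce^{-\kappa'|s|}$, and Schauder estimates give (4.2).

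To get (4.3), use (4.10) where $|s|\le C'y$ and (4.2) where $|s|\ge C'y$, with $C'$ large.

Finally, suppose $V_s$ had no uniform positive lower bound on $\{|s|\le R\}$. Pass to a limit of solutions, translating in $y$ if necessary. The limit of $V_s$ is a nonnegative solution of the linearized problem with a zero. It vanishes identically by the strong maximum principle and Hopf's lemma, contradicting (4.2). The lower bound for $V_s$ on $\{|s|\le R+1\}$ keeps $V$ away from $\pm1$ on $\{|s|\le R\}$. This gives the bound for $g(V)$. ∎

## 5. A comparison result

**Proposition 5.1.** There are $\delta_0,R>0$, and for every $M\ge1$ there are $K,K',\varepsilon_0>0$, such that the following holds for $\varepsilon\le\varepsilon_0$. Let $O\subset\overline\Omega$ be relatively open. Let $d$ be smooth on $\overline O\times[t_0,t_1]$, with
$$
0\le1-|\nabla d|^2\le Md^2,\qquad|d_t|+|\Delta d|\le M,\qquad d_t-\Delta d\le M|d|-K'\varepsilon. \tag{5.1}
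$$
Assume one of the following:

- **(i)** $|\nabla d\cdot\nabla\rho-(\cos\alpha+K\varepsilon)|\le M(|d|+\rho)$.
- **(ii)** Condition (A) holds, and $\partial_Nd\ge\lambda-Md^2$ on $O\cap\Sigma$.

Suppose that $u_\varepsilon\ge1-\delta_0$ on $\{t=t_0,\ d\ge-R\varepsilon\}$. Suppose also that $u_\varepsilon\ge1-\varepsilon^2$ at the points of $(\overline O\setminus O)\times[t_0,t_1]$ where $d\ge-\sqrt\varepsilon$. Then
$$
u_\varepsilon\ge1-\delta_1\quad\text{on }\{d\ge R\varepsilon\}.
$$

*Proof.* Put $\mathcal N[u]=\varepsilon^2(u_t-\Delta u)+W'(u)$ and $\mathcal B[u]=-\varepsilon\partial_Nu+\sigma'(u)$. We construct a subsolution
$$
u^-=V(s,y)-Z,\qquad s=d/\varepsilon-\zeta(t),\quad y=\rho/\varepsilon.
$$
In case (i), $V$ is the corner layer with $\eta=K\varepsilon$. In case (ii), $V=q(s)$. The shift $\zeta$, of Fife–McLeod type [FM], will satisfy $\zeta(t_0)=0$, $0\le\zeta\le1$ and $0\le\varepsilon^2\zeta'\le1$. In particular $|d|\le\varepsilon(1+|s|)$. Let $\mathbf 1_*$ be the indicator function of $\{|s|\le R_0+1\}$.

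*Step 1: the residual of $V$.* In case (i), the chain rule and (4.1) give
$$
\begin{aligned}
\mathcal N[V]={}&\big(\varepsilon(d_t-\Delta d)-\varepsilon^2\zeta'\big)V_s+(1-|\nabla d|^2)V_{ss}-\eta\gamma e^{-\gamma y}g(V)\\
&-\varepsilon\Delta\rho\,V_y-2(\nabla d\cdot\nabla\rho-a)V_{sy}+(1-|\nabla\rho|^2)V_{yy},
\end{aligned}
$$
and $\mathcal B[V]=(a-\partial_Nd)V_s$. By (4.3), the second line is at most $C_M\varepsilon(e^{-\gamma y}+\eta)$. Using the rest of Proposition 4.1, we obtain
$$
\begin{aligned}
\mathcal N[V]&\le C_M\big(\varepsilon e^{-\gamma y}+(1+K)\varepsilon^2\big)-c_*\big(K\varepsilon e^{-\gamma y}+K'\varepsilon^2+\varepsilon^2\zeta'\big)\mathbf 1_*,\\
\mathcal B[V]&\le C_M\varepsilon.
\end{aligned} \tag{5.2}
$$
Here $C_M$ is independent of $K$ and $K'$, and $c_*>0$ is also independent of $M$.

In case (ii), the first estimate holds without the terms containing $e^{-\gamma y}$. By (A), $\mathcal B[V]\le Md^2g(q)\le C_M\varepsilon^2$.

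*Step 2: the correction.* Choose smooth functions $\chi,\chi_0:\mathbb R\to[0,1]$ as follows: $\chi=0$ for $s\le-1$ and $\chi=1$ for $s\ge1$, while $\chi_0=1$ for $|s|\le R_0$ and $\chi_0=0$ for $|s|\ge R_0+1$. Let $\Lambda_0=2c_1+\max_{[-2,2]}|\sigma''|$. For $\beta\in\{0,\gamma\}$ put
$$
P^\beta(s,y)=\big(\chi(s) p_+^\beta(y)+(1-\chi(s))p_-^\beta(y)\big)\Big(1-\tfrac12\chi_0(s)(1-e^{-2\Lambda_0y})\Big).
$$
Then $P^\beta\ge\frac12e^{-\beta y}$, and $P^\beta$ and its first two derivatives are $O(e^{-\beta y})$. At $y=0$ we have $P_s^\beta=0$. There, the second factor adds $\chi_0\Lambda_0P^\beta$ to $-P_y^\beta$.

Let $E(t)=\delta e^{-c_1(t-t_0)/(2\varepsilon^2)}$, and define
$$
Z=(E+K_2\varepsilon^2)P^0+K_1\varepsilon P^\gamma,\qquad Y=E+K_2\varepsilon^2+K_1\varepsilon e^{-\gamma y}.
$$
Then $Y/2\le Z\le CY$, and $Z\le\delta_1/2$ for small $\delta$ and $\varepsilon$. We claim that for every $z\in[V-Z,V]$,
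$$
\begin{aligned}
\varepsilon^2(Z_t-\Delta Z)+W''(z)Z&\ge\tfrac12c_1Y-C_*Y\mathbf 1_*,\\
-\varepsilon\partial_NZ+\sigma''(z)Z&\ge c_1Y\quad\text{on }\Sigma,
\end{aligned} \tag{5.3}
$$
where $C_*$ is independent of $M,\delta,K_1,K_2$, provided $\varepsilon M\le1$.

For $|s|\ge R_0+1$ we have $P^\beta=p_\pm^\beta(y)$. By (4.11) and (3.1), the left side of the first inequality is then at least $(2c_1-c_1/2-C\varepsilon)Z$. For $|s|\le R_0+1$, the derivative bounds on $P^\beta$ suffice. The second inequality follows from (3.1) if $|s|\ge R_0$, and from the choice of $\Lambda_0$ otherwise.

*Step 3: choice of constants.* Choose, in this order,
$$
K_1=\frac{2C_M}{c_1},\quad K=\frac{C_*K_1}{c_*},\quad K_2=2+\frac{2C_M(1+K)}{c_1},\quad K'=\frac{C_*K_2}{c_*}.
$$
In case (ii), keep these values of $K_2$ and $K'$, but set $K_1=0$ in $Z$ and $Y$. Define $\zeta$ by $\varepsilon^2\zeta'=C_*E/c_*$. The required bounds on $\zeta$ hold for a small $\delta$ that is independent of $M$.

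Subtracting (5.3) from (5.2) and using the mean value theorem, we get $\mathcal N[u^-]\le0$ and $\mathcal B[u^-]\le0$.

*Step 4: comparison.* Put $\delta_0=\delta/2$. Choose $R\ge R_0+1$ with $V\le-1+\delta_0$ for $s\le-R$. At time $t_0$ we have $u^-\le1-\delta_0$ everywhere, and $u^-\le-1$ where $d\le-R\varepsilon$. At all times $Z\ge\varepsilon^2$. So $u^-\le1-\varepsilon^2$ everywhere, and by (4.2), $u^-\le-1$ where $d\le-\sqrt\varepsilon$.

Thus $u^-\le u_\varepsilon$ at time $t_0$ and on $(\overline O\setminus O)\times[t_0,t_1]$. The comparison principle gives $u^-\le u_\varepsilon$ throughout. Where $d\ge R\varepsilon$ we have $s\ge R_0$, and so $u^-\ge1-\delta_1$. ∎

Below, a *truncated signed distance* is a signed distance function composed with a fixed smooth function $\vartheta$. Here $0\le\vartheta'\le1$, $\vartheta(s)=s$ near $0$, and $\vartheta'=0$ outside a small interval. For a smooth moving hypersurface, it satisfies the first two conditions in (5.1). We write $\operatorname{ct}(a)=a/\sqrt{1-a^2}$.

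## 6. Proof of Theorem 3

Since $\Gamma_t$ meets $\Sigma$ transversally, $|f|$ is comparable to $\operatorname{dist}(\cdot,\Gamma_t)$ on $\overline\Omega$.

We first perturb the angle. On $\Sigma$, near the contact set, $k=|\nabla^\top f|$ is smooth and positive. The function $k\cot\alpha-\partial_Nf$ vanishes where $f=0$, so it equals $\beta f$ for a smooth function $\beta$. Extend $k$ and $\beta$ smoothly from a neighbourhood of the contact set, and put
$$
f^a=e^{\beta\rho}f+(\operatorname{ct}(a)-\cot\alpha)k\rho.
$$
On $\Sigma$, near the contact set, $\partial_Nf^a=\operatorname{ct}(a)|\nabla^\top f^a|$. Equivalently, $\partial_Nf^a=a|\nabla f^a|$. Since $\mathcal M[f^{\cos\alpha}]=0$ on $\Gamma_t$, we also have, in $\overline\Omega$ near $\Gamma_t$,
$$
|\mathcal M[f^a]|\le C(|f^a|+|a-\cos\alpha|).
$$

Take $a=\cos\alpha+K\varepsilon$ and $F^\varepsilon=f^a-\Lambda\varepsilon e^{\Lambda t}$. On $\Gamma_t^\varepsilon:=\{F^\varepsilon=0\}\cap\overline\Omega$,
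$$
\mathcal M[F^\varepsilon]\le(C\Lambda-\Lambda^2)\varepsilon e^{\Lambda t}+CK\varepsilon\le-\Lambda\varepsilon, \tag{6.1}
$$
if $\Lambda$ is large in terms of $K$.

Let $d$ be the truncated signed distance to $\{F^\varepsilon(\cdot,t)=0\}$, positive where $F^\varepsilon>0$. As $\varepsilon\to0$, it converges smoothly to a limit that does not depend on $K$ or $\Lambda$. By transversality, for $x\in\overline\Omega$,
$$
\operatorname{dist}(x,\Gamma_t^\varepsilon)\le C|d|,\qquad\operatorname{dist}(x,\Gamma_t^\varepsilon\cap\Sigma)\le C(|d|+\rho),
$$
whenever the right sides are small. On $\Gamma_t^\varepsilon$ we have $d_t-\Delta d=\mathcal M[F^\varepsilon]/|\nabla F^\varepsilon|$. On $\Gamma_t^\varepsilon\cap\Sigma$ we have $\nabla d\cdot\nabla\rho=a$.

By Lipschitz continuity and (6.1), there are therefore $M,c>0$, independent of $K$ and $\Lambda$, with the following property. For small $\varepsilon$, condition (i) and the first two conditions in (5.1) hold, and
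$$
d_t-\Delta d\le M|d|-c\Lambda\varepsilon.
$$
Fix this $M$, then $K$ and $K'$ from Proposition 5.1, and then a large $\Lambda\geq K'/c$.

At $t=0$, the set $\{d\ge-R\varepsilon\}$ lies in $\{f\ge c'(\Lambda-CR-CK)\varepsilon\}$ for some $c'>0$. For large $\Lambda$, the initial hypothesis gives $u_\varepsilon(0)\ge1-\delta_0$ there. Proposition 5.1 with $O=\overline\Omega$ now yields $u_\varepsilon\ge1-\delta_1$ on $\{f\ge C_2\varepsilon\}$, for some $C_2$.

Apply Lemma 3.1 with $F=\kappa'(f-C_2\varepsilon)$ and $\kappa'$ small. This gives (1.3) where $f>0$. The other side follows by symmetry. ∎

## 7. The level-set flow

### 7.1 Proof of Theorem 2

We use the comparison principle for (1.2) ([Ba, Theorem 3.1]; see also [IS]). It states that a bounded upper semicontinuous subsolution lies below a bounded lower semicontinuous supersolution if it does so at $t=0$.

To show that $\chi$ is a supersolution, it suffices to exclude three cases whenever $\varphi$ is smooth and $\chi-\varphi$ has a strict local minimum at $z_0=(x_0,t_0)$ with $t_0>0$:

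1. $x_0\in\Omega$, $\nabla\varphi=0$, $D^2\varphi=0$ and $\varphi_t<0$.
2. $x_0\in\Omega$, $\nabla\varphi\ne0$ and $\mathcal M[\varphi]<0$.
3. $x_0\in\Sigma$, $\partial_N\varphi>\cos\alpha\,|\nabla\varphi|$ and $\mathcal M[\varphi]<0$.

The reduction to $D^2\varphi=0$ in case 1 is standard [BG].

We follow the geometric strategy of [BS, BD]. Let $G\subset\overline\Omega\times[0,\infty)$ be the set of points having a relative neighbourhood on which $u_\varepsilon\ge1-\delta_1$ for all small $\varepsilon$. This set is relatively open. Apply Lemma 3.1 with $F=\kappa'(r^2-|x-x_0|^2-|t-t_0|^2)$. It shows that on every compact subset of $G\cap\{t>0\}$,
$$
1-u_\varepsilon\le Ce^{-c/\varepsilon}. \tag{7.1}
$$

We will prove that $\{\Phi_0>0\}\times\{0\}\subset G$, and that $\chi=(1+\max|\Phi_0|)\mathbf 1_G$ is a supersolution. Comparison then gives $\{\Phi>0\}\subset G$. The theorem follows from (7.1) and symmetry.

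**Shrinking balls.** Let $r(t)=\sqrt{r^2-2n(t-t_*)}$ for $0\le t-t_*\le r^2/(4n)$. Let $d$ be a truncation of $r(t)-|x-x_1|$. On $\{d=0\}$ we have $d_t-\Delta d=-1/r(t)<0$. So (5.1) holds for some $M$ and all small $\varepsilon$.

Condition (ii) holds for large $M$ if $\overline B_r(x_1)\subset\Omega$. It also holds if $x_1=x_0+\lambda'rN(x_0)$ with $x_0\in\Sigma$ and $r$ small, because on $\{d=0\}\cap\Sigma$,
$$
\partial_Nd=\frac{(x_1-x)\cdot N(x)}{r(t)}=\frac{\lambda'r+O(r^2)}{r(t)}>\lambda.
$$

In either situation, suppose $u_\varepsilon(t_*)\to1$ uniformly on $\overline B_{2r}(x_1)\cap\overline\Omega$. Then Proposition 5.1 with $O=\overline\Omega$ shows that $G$ contains the points with $d>0$ and $t_*<t<t_*+r^2/(4n)$. If $t_*=0$, it also contains those with $d>0$ and $t=0$. This proves $\{\Phi_0>0\}\times\{0\}\subset G$.

**The supersolution property.** If $z_0\in G$, then $\chi$ is locally constant and none of the three cases can occur. So assume $z_0\notin G$, and normalize $\varphi(z_0)=0$. Since the minimum is strict, near $z_0$ we have
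$$
\{\varphi\ge0\}\setminus\{z_0\}\subset G. \tag{7.2}
$$
In each case we show that $z_0\in G$, which is a contradiction.

*Case 1.* For small $r$, Taylor's formula gives $\varphi>0$ on $\overline B_{2r}(x_0)\times\{t_0-r^{5/2}\}$. Since $r^{5/2}<r^2/(4n)$, (7.1) and a shrinking ball give $z_0\in G$.

*Cases 2 and 3.* We first construct, near $z_0$, smooth functions $f^a$ depending smoothly on $a$, such that
$$
f^{\cos\alpha}\le\varphi\ \text{ in }\overline\Omega,\qquad f^{\cos\alpha}(z_0)=0,\qquad\nabla f^{\cos\alpha}(z_0)\ne0,\qquad\mathcal M[f^{\cos\alpha}](z_0)<0.
$$

In case 2, take $f^a=\varphi$. Do the same in case 3 if $\nabla^\top\varphi(z_0)=0$, extending $\varphi$ smoothly across $\Sigma$. In that situation $\nabla\varphi(z_0)$ is a positive multiple of $N$.

In the remaining situation, $k(x,t)=|\nabla^\top\varphi|(\pi(x),t)$ is positive near $z_0$, and $\partial_N\varphi>k\cot\alpha$. Put
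$$
f^a(x,t)=\varphi(\pi(x),t)+\operatorname{ct}(a)k\rho+\Lambda\rho^2.
$$
The last term contributes $-2\Lambda\sin^2\alpha$ to $\mathcal M[f^{\cos\alpha}](z_0)$, which is therefore negative for large $\Lambda$. For this fixed $\Lambda$, we have $\varphi-f^{\cos\alpha}\ge c\rho-C\rho^2\ge0$ near $z_0$. Also $\partial_Nf^a=a|\nabla f^a|$ on $\Sigma$.

Let $d^{a,h}$ be the signed distance to $\{f^a(\cdot,t)+h=0\}$, positive where $f^a+h>0$. Choose a small cylinder $\overline O\times[t_0-r,t_0+r]$, with $O=B_r(x_0)\cap\overline\Omega$ and $r<t_0$. For $(a,h)$ near $(\cos\alpha,0)$, the function $d=d^{a,h}$ is smooth on this cylinder, with uniform bounds, and $d_t-\Delta d\le-c<0$.

Where we chose $f^a=\varphi$, condition (ii) holds. In the remaining situation, transversality gives $|\nabla d\cdot\nabla\rho-a|\le M(|d|+\rho)$, with $M$ independent of $(a,h)$. So (i) holds once we take $a=\cos\alpha+K\varepsilon$.

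By (7.2), the set $\{d^{\cos\alpha,0}\ge0\}$ meets the bottom and the lateral boundary of the cylinder in a compact subset of $G$. Fix a small $h>0$. Then, for all small $\varepsilon$, the set $\{d^{a,h}\ge-\sqrt\varepsilon\}$ meets them inside one fixed compact subset of $G\cap\{t>0\}$. By (7.1), $u_\varepsilon\ge1-\varepsilon^2$ there.

Proposition 5.1 now gives $u_\varepsilon\ge1-\delta_1$ on $\{d^{a,h}\ge R\varepsilon\}$. This set contains a fixed neighbourhood of $z_0$. Hence $z_0\in G$. ∎

### 7.2 Sharpness of (A)

**Proposition 7.1.** Assume (B), and suppose $|\sigma'(s_0)|>g(s_0)$ for some $s_0\in(-1,1)$. Then the conclusion of Theorem 2 fails in $\Omega=\{1<|x|<3\}$.

*Proof.* By symmetry, assume $\sigma'(s_0)>g(s_0)$. Solve
$$
Q''+\kappa Q'=W'(Q),\qquad Q(0)=s_0,\qquad g(s_0)<Q'(0)<\sigma'(s_0).
$$
For $\kappa=0$, the solution increases to $1$ at a finite point $y_1$, with positive slope. The same is therefore true for small $\kappa>0$.

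For small $\varepsilon$, the function $Q((|x|-1)/\varepsilon)$ is a supersolution of (1.1) on $\{1\le|x|\le1+\varepsilon y_1\}$, and it equals $1$ on the outer edge. So the solution with initial data $q((|x|-2)/\varepsilon)$ satisfies $u_\varepsilon\le s_0$ on $\{|x|=1\}$ for all time.

Now take $\Phi_0=|x|^2-4$. Let $h$ be smooth and nondecreasing, with $h(s)\le s$, $h(s)=s$ for $s\le1$, and $h$ constant for $s\ge2$. Then $h(|x|^2-4+2(n-1)t)$ is a subsolution of (1.2). Hence $\Phi>0$ on all of $\overline\Omega$ for $t\ge2$, although $u_\varepsilon\not\to1$ on the inner wall. ∎
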